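\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{MTheorem}{Main Theorem}
\newtheorem*{Conjecture}{Conjecture}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\db{\bar\partial}
\def\ddc{i\partial\bar\partial}
\def\eps{\varepsilon}
\def\vL{\mathcal{L}}
\def\vN{\mathcal{N}}

\begin{document}
\title[Movable Singularities and Complete Vector Fields]{Movable Singularities of Algebraic Differential Equations and Limits of Complete Vector Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider an algebraic differential equation of arbitrary order. We prove that if it has a movable singularity, or a movable singularity other than a pole, then it has one around which the solution can be continued. It follows that a polynomial vector field on $\C^n$ which is a limit of complete holomorphic vector fields is complete.
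\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Main Result}
By an {\em algebraic differential equation} of order $n\ge1$ we shall mean a triple $(V,\pi,X)$, where
\begin{itemize}
\item[(i)] $V\subset\C^N$ is a smooth connected affine variety of dimension $n+1$;
\item[(ii)] $\pi:V\to\C$ is a regular function (the independent variable);
\item[(iii)] $X$ is an algebraic vector field on $V$ such that $X(\pi)=1$.
\end{itemize}
A {\em solution at} $a\in\C$ is a germ $z:(\C,a)\to V$ with $\pi(z(t))=t$ and $z'=X(z)$. An open disc $\Delta\subset\C$ is {\em regular} if the fibers of $\pi$ over $\Delta$ are nonempty and connected.

For instance, an equation $P(t,y,\ldots,y^{(n)})=0$, with $P$ irreducible over $\overline{\C(t)}$, gives such a triple on $V=\{P=0,\ \partial P/\partial y^{(n)}\ne0\}$. In this case, every disc which avoids a certain finite set is regular.

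We say that the equation has {\em no movable singularities} on $\Delta$ if each solution at a point of $\Delta$ extends holomorphically to $\Delta$. It has the {\em Painlev\'e property} on $\Delta$ if each such solution extends meromorphically to $\Delta$, as a map into $\C^N$.

These properties can fail because of natural boundaries. Our main result says that such a failure can always be observed by turning around a small disc.

\begin{Definition}\label{def-isolated}
Let $A>0$. A solution $z$ at $a$ has an {\em $A$-isolated singularity} at $b\ne a$ if
\begin{enumerate}[(i)]
\item $z$ continues holomorphically along every path $\gamma$ in $\C\setminus\{b\}$ which starts at $a$ and satisfies
$$\int_\gamma\frac{|dt|}{|t-b|}\le A;$$
\item $z$ does not extend holomorphically to the disc $\{|t-a|<2|b-a|\}$.
\end{enumerate}
It has an {\em $A$-isolated nonpolar singularity} at $b$ if both conditions hold with ``meromorphically'' in place of ``holomorphically''.
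\end{Definition}

Thus, for $A\ge9$, the solution can be continued around the annulus
$$e^{7-A}|b-a|<|t-b|<e^{A-7}|b-a|,$$
and it is either multivalued there or does not extend across the inner disc.

\begin{MTheorem}
Let $\Delta$ be a regular disc for an algebraic differential equation of any order, and let $A>0$.
\begin{enumerate}[(a)]
\item If the equation has movable singularities on $\Delta$, then some solution has an $A$-isolated singularity.
\item If the equation does not have the Painlev\'e property on $\Delta$, then some solution has an $A$-isolated nonpolar singularity.
\end{enumerate}
In both cases, the paths and the disc of Definition~\ref{def-isolated} lie in $\Delta$.
\end{MTheorem}

\begin{Corollary}\label{cor-painleve}
The Painlev\'e property holds on a regular disc $\Delta$ if and only if every solution which can be continued meromorphically once around a circle in $\Delta$ extends meromorphically to the interior of that circle.
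\end{Corollary}

Recall that a holomorphic vector field is {\em complete} if all its solutions are entire.

\begin{Corollary}\label{cor-closed}
For an algebraic vector field $X$ on a smooth affine variety $W$, the following conditions are equivalent:
\begin{enumerate}[(i)]
\item $X$ is complete;
\item $X$ is a locally uniform limit of complete holomorphic vector fields on $W$;
\item the maximal analytic continuation of each solution is single-valued, on a simply connected domain of $\C$.
\end{enumerate}
In particular, the complete polynomial vector fields of degree at most $d$ on $\C^n$ form a closed set, for all $n$ and $d$.
\end{Corollary}

\begin{Corollary}\label{cor-growth}
There exists a single function $\mathcal{G}:\R_{>0}\to\R_{>0}$ with the following property. Let $z'=P(t,z)$ be a polynomial system with complex coefficients, of any dimension and degree, all of whose solutions are entire. Then each solution satisfies $\|z(t)\|\le\mathcal{G}(|t|)$ for $|t|$ large enough.
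\end{Corollary}

\subsection{Previous Works}
For equations of order one, Painlev\'e \cite{Pa} proved that the movable singularities are poles or algebraic branch points. Movable natural boundaries appear in order three, in the equations of Halphen \cite{Hal} and Chazy \cite{Ch}.

The usual tests for the Painlev\'e property (see \cite{ARS}) examine the solutions near isolated singular points. They leave open whether, in higher order, the property can fail only through boundaries that no solution encircles. Corollary~\ref{cor-painleve} excludes this.

Limits of complete holomorphic vector fields were studied by Buzzard and Forn{\ae}ss \cite{BF} and by Forstneri\v c \cite{Fo}. The implication (ii)$\Rightarrow$(iii) of Corollary~\ref{cor-closed} is proved in \cite{Fo} on every Stein manifold. In that generality, neither condition implies completeness (see Example~\ref{ex-FB}).

Complete algebraic vector fields were classified by Brunella \cite{Br1} on $\C^2$ and by Anders\'en \cite{An} on $(\C^*)^n$. Bustinduy and Giraldo \cite{BG} give a criterion for completeness on $\C^2$. In \cite{RR}, Rebelo and Reis estimate the domains of the solutions in arbitrary dimension, and obtain restrictions on complete polynomial vector fields. To our knowledge, it was not known whether completeness is a closed condition for polynomial vector fields on $\C^n$ when $n\ge3$.

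For entire and meromorphic solutions of algebraic differential equations of arbitrary order, a growth bound by iterated exponentials is conjectured (see \cite{Hay}). Corollary~\ref{cor-growth} gives a nonexplicit bound for systems without movable singularities.

Our proof adapts the transgression form of Bott \cite{Bo} to the Monge--Amp\`ere calculus of Bedford and Taylor \cite{BT}. The use of a radius as an additional plurisubharmonic variable goes back to Kiselman \cite{Ki}. Related ideas appear in Brunella's theorem on the variation of the Poincar\'e metric \cite{Br2}, and in the link between this metric and large annuli found by Beardon and Pommerenke \cite{BP}.

\subsection{Overview of the Paper}
Let $R(p)$ be the radius of the largest disc on which the solution through $p$ exists. The function $-\log R$ is plurisubharmonic and has logarithmic growth, so its Monge--Amp\`ere masses are finite (section~\ref{sect-radius}). Near an isolated singularity $b$ we have $R=|t-b|$, and $-\log R$ is harmonic along the solution. We therefore look for points where $-\log R$ is almost harmonic along the solution, at the scale $R$.

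In section~\ref{sect-average} we average $-\log R$ along the solutions. The radius of the average is fixed by an implicit equation, which preserves plurisubharmonicity. After $L$ steps we get a function $\psi$, whose normalized Laplacian along the solutions is denoted by $K$.

Where $K$ is bounded below, Bott's form is a primitive of the Monge--Amp\`ere measure of $\psi$, up to an error term (section~\ref{sect-local}). The central estimate says that the holomorphic arguments of this primitive are controlled by $\ddc\psi$ alone, with no contribution from $\partial\psi$.

If $K$ were bounded below wherever $R$ is small, Stokes' formula would then bound the total mass by the square root of its tail, which is absurd. So $K$ tends to zero along a sequence of points, and we show that $R\sim|t-b|$ on a long chain of discs starting at these points (section~\ref{sect-global}).

\subsection{Two Examples}
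The first example shows that we cannot take $A=\infty$ in the Main Theorem.

\begin{Example}
Consider Halphen's system
$$x_i'=x_jx_k-x_i(x_j+x_k),\qquad\{i,j,k\}=\{1,2,3\},$$
on the affine variety $\{x\in\C^3\mid x_1,x_2,x_3\mbox{ are distinct}\}$. Each solution is single-valued on one side of a circle or a line, which is a natural boundary (see \cite{Hal}, \cite{Gu}). So no solution has an isolated singular point. The Main Theorem finds the solutions which are defined outside very small discs.
\end{Example}

The second one shows that Corollary~\ref{cor-closed} fails for transcendental vector fields.

\begin{Example}\label{ex-FB}
Let $f$ be a biholomorphism from $\C^2$ onto a proper subdomain, which is a locally uniform limit of automorphisms $f_j$ (a Fatou--Bieberbach map, see \cite{RoRu}). Choose a constant vector field $v$ whose flow does not preserve $f(\C^2)$. The vector fields $f_j^*v$ are complete, and their limit $f^*v$ is not.
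\end{Example}

\subsection{Notations}
\begin{itemize}
\item We write {\em psh} for plurisubharmonic, and $dA$ for the area measure on $\C$.
\item The {\em Levi form} of a function $u$ is $\sum u_{z_k\bar z_l}v_k\overline{v'_l}$. If $H$ is a semipositive Hermitian form, we put $|v|_H=H(v,v)^{1/2}$, and we also write $H$ for the associated real $(1,1)$-form.
\item $\ell=\log(1+\|z\|^2)$ and $\omega=\ddc\ell$ on $V$.
\item $\vL$ is the set of psh functions $u$ on $V$ such that $-C\le u\le C(1+\ell)$ for some $C$.
\item $\chi:\R\to[0,1]$ is smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
\item $J(\tau)=\mathrm{const}\cdot\exp(-1/(1-|\tau|^2))$ for $|\tau|<1$ and $J=0$ elsewhere, with $\int J\,dA=1$. Notice that $\sqrt J$ is smooth.
\end{itemize}

\section{The Radius of Existence}\label{sect-radius}
\subsection{Vector Fields on Stein Manifolds}
Let $Y$ be a holomorphic vector field on a Stein manifold $M$, with local flow $\Phi_t$. A path in $\C$ starting at $0$ {\em can be followed from} $p\in M$ if the germ $t\mapsto\Phi_tp$ continues along it as a holomorphic map into $M$. Two points are {\em similar} if the same paths can be followed from both.

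Let $R(p)\in(0,\infty]$ be the radius of the largest disc centered at $0$ to which $t\mapsto\Phi_tp$ extends. We put
$$\varrho=\min(R,1),\qquad\varphi^0=-\log\varrho.$$

\begin{Lemma}\label{lem-radius}
The function $\varphi^0$ is psh, and $|\varrho(\Phi_tp)-\varrho(p)|\le|t|$ for $|t|<\varrho(p)$.
\end{Lemma}
\begin{proof}
We have $R(\Phi_tp)\ge R(p)-|t|$, and the roles of the two points can be exchanged if $R(\Phi_tp)>|t|$. This gives the inequality.

Embed $M$ as a closed submanifold of an affine space. Then $R(p)$ is the radius of convergence of a series $\sum a_k(p)t^k$ with holomorphic coefficients. Hence $-\log R=\limsup\frac1k\log\|a_k\|$, where the functions on the right are psh and locally uniformly bounded above. By continuous dependence on initial conditions, $-\log R$ is upper semicontinuous. Fatou's lemma gives the sub-mean value inequality.
\end{proof}

\subsection{A Stein Model for the Equation}
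From now on, we assume the hypothesis of (a) or of (b) in the Main Theorem. Let $F(z,t)$ be the local flow of $X$. We define a pair $(M,Y)$ as follows.
\begin{itemize}
\item In case (a), $M=V\times\C$, with coordinates $(w,s)$, and $Y=X+\partial/\partial s$.
\item In case (b), $M$ is the unbranched Riemann domain over $V\times\C$ obtained by simultaneous meromorphic continuation of the components of $F$ from $V\times\{0\}$, and $Y=\partial/\partial t$.
\end{itemize}
In case (b), $M$ is Stein by the theorem of Levi and Oka: the domain of existence of a family of meromorphic functions over a Stein manifold is Stein \cite{KS}. In both cases, we identify $V$ with $V\times\{0\}\subset M$.

\begin{Proposition}\label{prop-model}
The pair $(M,Y)$ has the following properties.
\begin{enumerate}[(i)]
\item A neighborhood $\vN$ of $V$ in $M$ is identified with an open subset of $V\times\C$, in such a way that $Y=X+\partial/\partial s$ and each $(w,s)\in\vN$ is similar to $(w,0)$.
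\item $\varphi^0|_V\in\vL$.
\item $\varphi^0|_V$ is unbounded on $\pi^{-1}(Q)$, for some compact set $Q\subset\Delta$.
\end{enumerate}
\end{Proposition}
\begin{proof}
Item (i) is clear in case (a). In case (b), let $p\in M$ be reached from $V$ by following a path along which $F$ is holomorphic. The germ of $F$ at $p$ has the form $F(w(z),t-t(p))$, where $w$ is a local biholomorphism of $V$. Hence $p$ is similar to the point $F(p)\in V$. The coordinates $(w,s)=(F(z,t),t)$ near $V$ now give (i).

The field $X$ is the restriction of a polynomial vector field on $\C^N$, say of degree $d$. Cauchy's existence theorem gives $R(w)\ge C^{-1}(1+\|w\|)^{-d}$ on $V$. This proves (ii).

By the hypothesis and the monodromy theorem, there are $w\in V$ and a path $\gamma$ with $\pi(w)+\gamma\subset\Delta$ which cannot be followed from $w$. The function $R$ tends to $0$ along the maximal part of $\gamma$ which can be followed. In case (b), the polar set of $F$ meets the orbit in a discrete set, which we avoid by small perturbations. The points so obtained are similar to points of $V$ which lie over a compact neighborhood of $\pi(w)+\gamma$. This proves (iii).
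\end{proof}

\subsection{Masses and Rank}
Fix a disc $D$ with $Q\subset D\Subset\Delta$, and a smooth function $\vartheta_0:\C\to[0,1]$ which is positive exactly on $D$. Put $\vartheta=\vartheta_0(\pi)\,i\,d\pi\wedge d\bar\pi$. For $u\in\vL$ and $1\le k\le n$, we define
$$m_k(u)=\int_V(\ddc u)^k\wedge\omega^{n-k}\wedge\vartheta.$$
Since $V$ is algebraic, $\int_V\omega^{n+1}<\infty$. Moreover, $\vartheta\le C\,\ddc\log(1+|\pi|^2)$. So Lemma~\ref{lem-comparison} of Appendix~A shows that these masses are finite, and that
\begin{equation}\label{eq-monot}
u\le Bv+C\quad\Longrightarrow\quad m_k(u)\le B^km_k(v).
\end{equation}

\begin{Lemma}
We have $m_1(\varphi^0)>0$.
\end{Lemma}
\begin{proof}
Suppose not. By (\ref{eq-monot}), the psh function $v=\log(1+e^{\varphi^0})$ also has $m_1(v)=0$. Then $\varphi^0$ and $v$ are both pluriharmonic on almost every fiber of $\pi$ over $D$. This forces $\varphi^0$ to be constant on these fibers, since they are connected. Local sections of $\pi$ show that the constants are bounded near $Q$. Hence $\varphi^0$ is bounded almost everywhere, and therefore everywhere, over a neighborhood of $Q$. This contradicts Proposition~\ref{prop-model}.
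\end{proof}

The {\em rank} $\nu\in\{1,\ldots,n\}$ is the largest integer such that $m_\nu(\varphi^0)>0$.

\section{Averaging Along the Orbits}\label{sect-average}
\subsection{Admissible Functions}
The constructions of this subsection and the next one apply to any holomorphic vector field on a Stein manifold. We shall say that a function $\varphi$ is {\em $B$-admissible} if it is subharmonic along the orbits and
$$-\log\varrho\le\varphi\le-\log\varrho+B.$$
Given such a function and a point $p$, consider the smooth function
$$\Psi(t,x)=\int\varphi(\Phi_\tau p)\,e^{-2x}J\big(e^{-x}(\tau-t)\big)\,dA(\tau),\qquad|t|+e^x<\varrho(p).$$
It is nondecreasing in $x$, and $\Psi(0,x)\ge\varphi(p)\ge-\log\varrho(p)$. Hence the equation
\begin{equation}\label{eq-implicit}
x+\Psi(0,x)=-\log100
\end{equation}
has a unique root $x$, and $e^x\le\varrho(p)/100$. We define the {\em averaging radius} and the {\em average} of $\varphi$ by
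$$r(p)=e^x,\qquad T\varphi(p)=\Psi(0,x)=-\log(100\,r(p)).$$
Write $\psi=T\varphi$. For $t$ near $0$, put $\psi(t)=\psi(\Phi_tp)$ and $r(t)=r(\Phi_tp)$, so that $\log r(t)$ is the root of $x+\Psi(t,x)=-\log100$. Put also
$$q(t,\tau)=\frac{J\big((\tau-t)/r(t)\big)}{r(t)^2\,\big(1+\Psi_x(t,\log r(t))\big)}.$$

\begin{Lemma}\label{lem-average}
We have $\varphi\le\psi\le-\log\varrho+B+1$. The function $\psi(t)$ is smooth and, at $t=0$,
\begin{equation}\label{eq-scale}
r^k|\nabla^k\psi|\le C\quad(k\ge1),\qquad r\sqrt q+r^2|\nabla_t\sqrt q|\le C,
\end{equation}
where $C$ depends only on $B$ and $k$.
\end{Lemma}
\begin{proof}
The first assertion holds because $\varrho(\Phi_\tau p)\ge0.99\,\varrho(p)$ for $|\tau|\le r$. In particular, $r$ is comparable to $\varrho(p)$. On the disc $|\tau|<\varrho(p)/2$, the function $\varphi(\Phi_\tau p)$ is within $B+1$ of a constant. So the derivatives of $\Psi$ of each positive order, with respect to $t/r$ and $x$, are bounded near the root. Since $1+\Psi_x\ge1$, the implicit function theorem gives (\ref{eq-scale}).
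\end{proof}

The {\em curvature} of $\psi$ is the bounded function
$$K(p)=r(p)^2\,\psi_{t\bar t}(0).$$

\subsection{The Levi Form of an Average}
Suppose for a moment that $\varphi$ is smooth and psh. Then $\psi$ is smooth. For $v\in T_pM$, we write
$$d_\tau(v)=\partial(\varphi\circ\Phi_\tau)(v),\quad\lambda_t(v)=\partial(\psi\circ\Phi_t)(v),\quad v_{t,\tau}=v-2(\tau-t)\lambda_t(v)Y(p).$$
Let $h_\tau$ and $H_t$ be the Levi forms at $p$ of $\varphi\circ\Phi_\tau$ and of $\psi\circ\Phi_t$.

\begin{Lemma}\label{lem-levi}
If $\varphi$ is smooth and psh, then
\begin{align}
\lambda_t(v)&=\int d_\tau(v)\,q(t,\tau)\,dA(\tau),\label{eq-grad}\\
H_t(v,v')&=\int h_\tau(v_{t,\tau},v'_{t,\tau})\,q(t,\tau)\,dA(\tau).\label{eq-levi}
\end{align}
In particular, $\psi$ is psh. For an arbitrary $B$-admissible $\varphi$,
\begin{equation}\label{eq-laplace}
\psi_{t\bar t}=\int|1-2(\tau-t)\psi_t|^2\,q(t,\tau)\,d\mu(\tau),
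\end{equation}
where $\mu$ is the positive measure $\partial_\tau\partial_{\bar\tau}\varphi(\Phi_\tau p)$. Hence $\psi$ is $(B+1)$-admissible.
\end{Lemma}
\begin{proof}
Moving the base point along the orbit, we can assume that $t=0$. Formula (\ref{eq-grad}) is the derivative of (\ref{eq-implicit}) with respect to $p$.

For a complex variable $y$, consider the two functions
$$\mathrm{Re}\,y+\int\varphi(\Phi_{e^y\tau}p)J(\tau)\,dA(\tau)+\log100\qquad\mbox{and}\qquad\mathrm{Re}\,y+\psi(p)+\log100.$$
Since $J$ is radial, they define the same real hypersurface, and the ratio of their differentials along it is $1+\Psi_x$. So their Levi forms have this same ratio on the complex tangent space, which consists of the vectors $(v,-2\lambda_0(v))$. At $y=\log r$, the differential of $(p,y)\mapsto\Phi_{e^y\tau}p$ sends such a vector to $D\Phi_{r\tau}(v_{0,r\tau})$. This proves (\ref{eq-levi}).

In dimension one, (\ref{eq-levi}) is (\ref{eq-laplace}), and its proof uses only the implicit equation. We apply it to smooth subharmonic regularizations of $\tau\mapsto\varphi(\Phi_\tau p)$. The corresponding functions $\Psi$ converge with all their derivatives, and the measures $\mu$ converge weakly. This gives (\ref{eq-laplace}) in general.
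\end{proof}

\subsection{Smooth Approximation}
On our manifold $M$, we define $\varphi^l=T^l\varphi^0$. For $l\ge1$, let $K^l$ be the curvature of $\varphi^l$. All these functions take equal values at similar points.

Fix a smooth strictly psh exhaustion $\mathfrak e$ of $M$, and let $M_j=\{\mathfrak e<j\}$. This is a Stein manifold, and we denote by $\varrho_j$ the function $\varrho$ associated to $(M_j,Y)$. The sequence $\varrho_j$ increases to $\varrho$.

\begin{Lemma}\label{lem-approx}
There exist smooth psh functions $\varphi^0_j$ on $M_j$, $1$-admissible for $(M_j,Y)$, such that $T^l\varphi^0_j$ decreases to $\varphi^l$ as $j\to\infty$, for each $l\ge0$.
\end{Lemma}
\begin{proof}
Let us show that $\varrho_j$ is continuous. It is lower semicontinuous by Lemma~\ref{lem-radius}. If $\varrho_j(p)<1$, the orbit of $p$ extends in $M$ beyond the circle $|t|=\varrho_j(p)$, and it meets $\{\mathfrak e=j\}$ on this circle. By strict subharmonicity, $\mathfrak e(\Phi_tp)>j$ at points $t$ arbitrarily close to the circle. This persists near $p$, so $\varrho_j$ is upper semicontinuous.

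By Richberg's theorem \cite{Ri}, a continuous strictly psh function is a uniform limit of smooth psh functions. Applying it to $-\log\varrho_j$ plus a small multiple of $\mathfrak e$, we get a smooth psh function $\varphi^0_j$ with
$$2^{-j}\le\varphi_j^0+\log\varrho_j\le2^{1-j}.$$
These functions decrease to $\varphi^0$. The left side of (\ref{eq-implicit}) is monotone in $\varphi$ and has slope at least one in $x$. Hence $T$ is monotone and commutes with decreasing limits.
\end{proof}

\section{Local Theory}\label{sect-local}
We fix an integer $L\ge1$ and a number $\delta>0$, and write
$$\varphi=\varphi^{L-1},\quad\psi=\varphi^L,\quad K=K^L,\qquad\varphi_j=T^{L-1}\varphi_j^0,\quad\psi_j=T\varphi_j.$$
The functions $\varphi$ and $\varphi_j$ are nonnegative and $L$-admissible. Let $r_j=e^{-\psi_j}/100$, and let $K_j$ be the curvature of $\psi_j$. The letter $C$ will denote constants which depend only on $L$, $\delta$ and the data fixed in section~\ref{sect-radius}.

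\subsection{Shells and Control Functions}
For an integer $c\ge0$, the {\em shell} of level $c$ is the set
$$\Sigma_{c,j}=\{p\in M_j\mid c\le\psi_j(p)\le c+1\}.$$
Put $a_c=e^{-c}/50$. Where $\psi_j<c+3$, we have $\varrho_j>e^{-c-3}>2a_c$. Hence
$$P^*_{c,j}(p)=\frac1{a_c}\int_{|\tau|<a_c}e^{\varphi_j(\Phi_\tau p)}\,dA(\tau)$$
is smooth and psh there, and $0<P^*_{c,j}\le3.2\,e^L$. The {\em control function} is
$$P_{c,j}=\begin{cases}\max\big(P^*_{c,j},\,4e^L(\psi_j-c-2)\big)&\mbox{if }\psi_j<c+3,\\4e^L(\psi_j-c-2)&\mbox{otherwise.}\end{cases}$$
It is psh on $M_j$, and it equals $P^*_{c,j}$ near $\Sigma_{c,j}$.

As $j\to\infty$, the functions $P_{c,j}$ decrease to the psh function $P_c$ given by the same formulas with $\varphi$ and $\psi$. On $\vN$, the function $P_c$ does not depend on $s$. Since $0\le P_c\le4e^L\varphi^0+C$, Lemma~\ref{lem-comparison} gives, uniformly in $c$,
\begin{equation}\label{eq-masses}
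m_\nu(P_c)\le C,\qquad\int_V(\ddc P_c)^{\nu+1}\wedge\omega^{n-\nu}\le C,\qquad m_{\nu+1}(P_c)=0\ \mbox{ if }\nu<n.
\end{equation}

\begin{Lemma}\label{lem-stability}
For each $c$ there exists $\eps_c>0$, independent of $j$, with the following property. If $p\in\Sigma_{c,j}$ and $P_{c,j}(p)-P_c(p)<\eps_c$, then
$$|\psi_j(p)-\psi(p)|<1\quad\mbox{and}\quad|K_j(p)-K(p)|<\delta.$$
\end{Lemma}
\begin{proof}
Since $0\le\varphi\le\varphi_j$, we have
$$\int_{|\tau|<a_c}(\varphi_j-\varphi)(\Phi_\tau p)\,dA\le a_c\big(P_{c,j}(p)-P_c(p)\big)<a_c\eps_c.$$
Let $\Psi_j$ and $\Psi$ be the functions associated to $\varphi_j$ and $\varphi$ at $p$. On the shell, $a_c/6\le r_j\le a_c/2$. So, for $|x-\log r_j(p)|\le1/2$, the difference $\Psi_j-\Psi$ and its derivatives of order at most two are $O(\eps_c)$ at $(0,x)$. The roots of the two equations (\ref{eq-implicit}) therefore differ by $O(\eps_c)$.

The curvature is a polynomial in $e^x$, $(1+\Psi_x)^{-1}$ and the derivatives of $\Psi$ of orders one and two, evaluated at the root. Since the derivatives of $\Psi_j$ of orders one to three are bounded, $K_j(p)-K(p)=O(\eps_c)$ as well.
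\end{proof}

\subsection{The Basic Estimate}
Let $g=\overline Y(\psi_j)$. At a point $p\in\Sigma_{c,j}$, we write $r=r_j(p)$, and we denote by $H$, $G$ and $S$ the Levi forms of $\psi_j$, $P_{c,j}$ and $g$, respectively. Notice that
\begin{equation}\label{eq-g}
\partial g(v)=H(v,Y),\qquad K_j=r_j^2\,Y(g)=r_j^2\,|Y|_H^2.
\end{equation}
In particular, $|Y|_H\le C/r$.

\begin{Proposition}\label{prop-basic}
On $\Sigma_{c,j}$, we have
$$|v|_H+|\partial\psi_j(v)|\le C|v|_G\qquad\mbox{and}\qquad|S(v,v')|\le\frac Cr\,|v|_H\,|v'|_G.$$
\end{Proposition}
\begin{proof}
We apply Lemma~\ref{lem-levi} to $\varphi_j$. All the integrals below are taken over $|\tau|\le r$, and all the derivatives in $t$ at $t=0$.

On this disc, $e^{\varphi_j(\Phi_\tau p)}\ge1/(Cr)$. Computing the Levi form of $P^*_{c,j}$, we get
$$\int\big(h_\tau(v,v)+|d_\tau(v)|^2\big)\,dA\le Cr^2|v|_G^2.$$
By (\ref{eq-scale}) and (\ref{eq-grad}), it follows that
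\begin{equation}\label{eq-lambda}
|\lambda_0(v)|+r|\partial_t\lambda_t(v)|\le C|v|_G.
\end{equation}
The subharmonic function $\varphi_j(\Phi_\tau p)$ has bounded oscillation on $|\tau|\le2r$. Hence
\begin{equation}\label{eq-riesz}
\int h_\tau(Y,Y)\,dA\le C,\qquad\mbox{and so}\qquad\int h_\tau(v_{0,\tau},v_{0,\tau})\,dA\le Cr^2|v|_G^2.
\end{equation}
Together with (\ref{eq-levi}) and (\ref{eq-lambda}), this proves the first estimate.

Next, $S(v,v')=\partial_{\bar t}H_t(v,v')$ and $\partial_{\bar t}\lambda_t(v)=H(v,Y)$. Since $h_\tau$ is antilinear in its second argument, the derivative of (\ref{eq-levi}) is
\begin{align*}
S(v,v')={}&2\int h_\tau(v_{0,\tau},v'_{0,\tau})\,\sqrt q\;\partial_{\bar t}\sqrt q\;dA\\
&-2H(v,Y)\int\tau\,h_\tau(Y,v'_{0,\tau})\,q\,dA\\
&+2\int h_\tau\big(v_{0,\tau},\,(\lambda_0(v')-\tau\,\partial_t\lambda_t(v'))\,Y\big)\,q\,dA.
\end{align*}
We apply the Cauchy--Schwarz inequality to each line, recalling that
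$$\int h_\tau(v_{0,\tau},v_{0,\tau})\,q\,dA=|v|_H^2,\qquad\int h_\tau(Y,Y)\,q\,dA\le Cr^{-2}.$$
By (\ref{eq-scale}) and (\ref{eq-riesz}), the first line is at most $Cr^{-1}|v|_H|v'|_G$. The second one is at most $C|H(v,Y)|\,|v'|_H$, and $|H(v,Y)|\le Cr^{-1}|v|_H$. By (\ref{eq-lambda}), the third one is at most $Cr^{-1}|v|_H|v'|_G$.
\end{proof}

\subsection{The Bott Form}
Fix a smooth convex function $f$ such that $f=0$ on $(-\infty,0]$ and $f'=1$ on $[1,\infty)$. Given an integer $c_0\ge1$, we define on $M_j$
$$u_j=f(\psi_j-c_0),\qquad\alpha=\partial\db u_j,\qquad\rho=Y(u_j),$$
$$\sigma=1-\chi(2K_j/\delta),\qquad\theta=\frac{\sigma r_j^2}{K_j}\,\partial g,\qquad\Xi=\alpha+\rho\,\db\theta.$$
These objects are smooth, because $\sigma=0$ where $K_j\le\delta/2$. The {\em Bott form} and the {\em defect form} are
$$\Pi=\theta\wedge\sum_{k=1}^\nu\binom\nu k\rho^k(\db\theta)^{k-1}\wedge\alpha^{\nu-k},\qquad E=(1-\sigma)\,\Xi^\nu-\nu\rho\,\theta\wedge\db\sigma\wedge\Xi^{\nu-1}.$$
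The forms $\alpha$, $\Xi$, $\Pi$ and $E$ vanish where $\psi_j<c_0$. The form $E$ also vanishes where $K_j>\delta$.

\begin{Lemma}\label{lem-bott}
If $\iota_Y$ denotes the contraction with $Y$, then
$$\alpha^\nu=-\db\Pi+\iota_Y(\theta\wedge\Xi^\nu)+E.$$
\end{Lemma}
\begin{proof}
By the binomial formula,
$$\db\Pi=\Xi^\nu-\alpha^\nu-\nu\,\theta\wedge\db\rho\wedge\Xi^{\nu-1}.$$
By (\ref{eq-g}), $\iota_Y\theta=\sigma$. As $Y$ is holomorphic, $\iota_Y$ anticommutes with $\db$, and so $\iota_Y\Xi=\db\rho-\rho\,\db\sigma$. Hence
$$\iota_Y(\theta\wedge\Xi^\nu)=\sigma\,\Xi^\nu-\nu\,\theta\wedge(\db\rho-\rho\,\db\sigma)\wedge\Xi^{\nu-1}.$$
It suffices to subtract these two identities.
\end{proof}

Given semipositive Hermitian forms $G_1,G_2$, we shall say that a $(k,l)$-form $\eta$ is {\em $(G_1,G_2)$-bounded} if
$$|\eta(v_1,\ldots,v_k,\overline{v'_1},\ldots,\overline{v'_l})|\le C\prod|v_a|_{G_1}\prod|v'_b|_{G_2}.$$
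This property is preserved by wedge products.

\begin{Lemma}\label{lem-bounded}
On $\Sigma_{c,j}$, the forms $\Pi$, $E$ and $e^c\,\theta\wedge\Xi^\nu$ are $(G,G)$-bounded. If $c\ge c_0+1$, the form $\db\psi_j\wedge\Pi$ is $(H,G)$-bounded. The constants do not depend on $c$, $c_0$ or $j$.
\end{Lemma}
\begin{proof}
By (\ref{eq-g}), $\db K_j(\bar v)=r^2S(Y,v)-2K_j\db\psi_j(\bar v)$. So Proposition~\ref{prop-basic} gives $|\db K_j(\bar v)|\le C|v|_G$, and the same bound holds for $\db\sigma$. The forms $r\,\partial g$ and $r\,\partial\db g$ are $(H,G)$-bounded. Hence $\theta/r$ and $(\db\theta)/r$ are $(H,G)$-bounded.

Moreover, $|\rho|\le C/r$ and $r\le e^{-c}$. Finally, $\alpha=f'\,\partial\db\psi_j+f''\,\partial\psi_j\wedge\db\psi_j$ is $(G,G)$-bounded, and it is $(H,G)$-bounded if $c\ge c_0+1$. Since $H\le CG$, the result follows.
\end{proof}

\section{Global Theory}\label{sect-global}
\subsection{Existence of Flat Sequences}
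We shall say that a sequence of points $p_i\in M$ is {\em $l$-flat} if $R(p_i)\to0$ and $K^l(p_i)\to0$.

\begin{Theorem}\label{thm-flat}
For every $L\ge1$, the set $\pi^{-1}(D)\subset V$ contains an $L$-flat sequence.
\end{Theorem}
\begin{proof}
Suppose the contrary. Since $\psi-\varphi^0$ is bounded, there exists $\delta>0$ such that, for every large integer $c_0$,
\begin{equation}\label{eq-hyp}
K\ge2\delta\quad\mbox{on}\quad\pi^{-1}(D)\cap\{\psi\ge c_0-1\}.
\end{equation}
By similarity, the same holds at the points of $\vN$ which lie over this set.

Let $m=m_\nu(\varphi^0)>0$ and $u=f(\psi-c_0)$. By (\ref{eq-monot}), $m_\nu(u)=m$. Given $\eps>0$, we make the following choices, in this order:
\begin{itemize}
\item a continuous function $\xi:V\to[0,1]$ with compact support, such that
$$\int_V\xi\,(\ddc u)^\nu\wedge\omega^{n-\nu}\wedge\vartheta>m-\eps;$$
\item an integer $c_1>c_0$ such that $\psi<c_1$ on $\mathrm{supp}\,\xi$;
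\item a large number $\Lambda$, such that $\zeta=\chi(\ell/\Lambda)$ equals $1$ on $\mathrm{supp}\,\xi$;
\item a smooth semipositive form $\vartheta'=\vartheta_1(s)\,i\,ds\wedge d\bar s$ of mass one, such that $\mathrm{supp}\,\zeta\times\mathrm{supp}\,\vartheta_1$ is a compact subset of $\vN$.
\end{itemize}
For $j$ large, this compact set lies in $M_j$, and $\psi_j<c_1$ on $\mathrm{supp}\,\xi\times\mathrm{supp}\,\vartheta_1$. Put
$$\beta=\omega^{n-\nu}\wedge\vartheta\wedge\vartheta',\qquad\chi_j=\chi(\psi_j-c_1+1),\qquad I_j=\int_\vN\zeta\chi_j\,(i\alpha)^\nu\wedge\beta.$$
All the limits in $j$ below are computed with the convergence theorem recalled in Appendix~A. First of all,
$$\liminf I_j\ge m-\eps.$$
On the other hand, $\beta$ is closed. By Lemma~\ref{lem-bott} and Stokes' formula,
\begin{equation}\label{eq-four}
I_j=i^\nu\int_\vN\Big(\zeta\,\db\chi_j\wedge\Pi+\chi_j\,\db\zeta\wedge\Pi+\zeta\chi_j\,\iota_Y(\theta\wedge\Xi^\nu)+\zeta\chi_jE\Big)\wedge\beta.
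\end{equation}
The integrand is supported in the shells $\Sigma_{c,j}$ with $c_0\le c\le c_1$. We write $G_c=\ddc P_{c,j}$, and estimate the four terms with Lemma~\ref{lem-bounded} and Lemma~\ref{lem-linear} of Appendix~B.

\smallskip
{\em First term.} It is supported in $\Sigma_{c_1,j}$, where $H=i\alpha$ and $\xi=0$. So its absolute value is at most
$$C\Big(\int(\zeta-\xi)(i\alpha)^\nu\wedge\beta\Big)^{1/2}\Big(\int\zeta\,G_{c_1}^\nu\wedge\beta\Big)^{1/2}.$$
By the choice of $\xi$ and (\ref{eq-masses}), the limit of this expression is at most $C\sqrt\eps$.

\smallskip
{\em Second term.} Choose a smooth convex function $f_1$ such that $f_1(0)=0$, $0\le f_1'\le C$ and $f_1''\ge(\chi')^2$. The function $v=\Lambda f_1(\ell/\Lambda)$ satisfies
$$0\le v\le C\ell,\qquad\ddc v\ge\Lambda\,i\partial\zeta\wedge\db\zeta.$$
Hence $\Lambda^{1/2}\,\db\zeta\wedge\Pi$ is $(G',G')$-bounded on $\Sigma_{c,j}$, where $G'=\ddc(P_{c,j}+v)$. By (\ref{eq-monot}), $m_\nu(P_c+v)\le C$. So the upper limit of the absolute value of this term is at most $C(c_1-c_0+1)\Lambda^{-1/2}$.

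\smallskip
{\em Third term.} By (\ref{eq-contract}), the contribution of $\Sigma_{c,j}$ is at most
$$Ce^{-c}\Big(\int\zeta\,G_c^\nu\wedge\beta\Big)^{1/2}\Big(\int\zeta\,G_c^{\nu+1}\wedge\omega^{n-\nu}\wedge\vartheta'+C'\!\int\zeta\,\vartheta_1\,G_c^{\nu+1}\wedge\widetilde\omega^{\,n-\nu}\wedge\vartheta\Big)^{1/2},$$
where $\widetilde\omega=\omega+i\,ds\wedge d\bar s$, and $C'$ depends on $\Lambda$ but not on $j$. Recall that $P_c$ does not depend on $s$. So the last integral tends to zero: for reasons of degree if $\nu=n$, and because $m_{\nu+1}(P_c)=0$ otherwise. The limits of the other two integrals are bounded by (\ref{eq-masses}). Summing over $c\ge c_0$, we get the upper limit $Ce^{-c_0}$.

\smallskip
{\em Fourth term.} At a point of $\Sigma_{c,j}$ where $E\wedge\beta\ne0$, we have $K_j\le\delta$. By (\ref{eq-hyp}) and Lemma~\ref{lem-stability}, $P_{c,j}-P_c\ge\eps_c$ at this point. So the contribution of $\Sigma_{c,j}$ is at most
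$$\frac C{\eps_c}\int\zeta\,(P_{c,j}-P_c)\,(\ddc P_{c,j})^\nu\wedge\beta,$$
which tends to zero.

\smallskip
Putting these estimates into (\ref{eq-four}), we obtain
$$m-\eps\le C\sqrt\eps+C(c_1-c_0+1)\Lambda^{-1/2}+Ce^{-c_0}.$$
We let $\Lambda\to\infty$, then $\eps\to0$, and finally $c_0\to\infty$. This gives $m\le0$, a contradiction.
\end{proof}

\subsection{Propagation of Flatness}
If $R(p)<\infty$, the map $t\mapsto\Phi_tp$ has a singular point $b$ on the circle $|t|=R(p)$. We shall call $b$ a {\em nearest singularity} of $p$. Notice that
\begin{equation}\label{eq-nearest}
R(\Phi_tp)\le|t-b|\quad\mbox{for }|t|<R(p),
\end{equation}
since otherwise the orbit would extend across $b$.

\begin{Lemma}\label{lem-step}
Let $(p_i)$ be an $l$-flat sequence, and let $b_i$ be a nearest singularity of $p_i$.
\begin{enumerate}[(i)]
\item $R(\Phi_tp_i)/|t-b_i|\to1$, uniformly for $|t|\le R(p_i)/200$.
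\item If $l\ge2$ and $|t_i|\le R(p_i)/200$, then $(\Phi_{t_i}p_i)$ is $(l-1)$-flat.
\end{enumerate}
\end{Lemma}
\begin{proof}
We are free to pass to subsequences. Put $R_i=R(p_i)$ and
$$U_i^k(t)=\varphi^k(\Phi_{R_it}\,p_i)+\log R_i,\qquad|t|<1/2,\quad0\le k\le l.$$
By Lemmas~\ref{lem-radius} and \ref{lem-average}, we can assume that $U^k_i$ converges locally uniformly to a bounded subharmonic function $U^k$, with all its derivatives if $k\ge1$. We can also assume that $b_i/R_i\to b$. The implicit equation is invariant under this rescaling and passes to the limit. So it relates $U^k$ to $U^{k-1}$ near $0$, and (\ref{eq-laplace}) holds for these functions.

By hypothesis, $U^l_{t\bar t}(0)=0$. By (\ref{eq-laplace}), the Laplacian of $U^{l-1}$ on the disc $|t|<e^{-U^l(0)}/100$ is carried by at most one point. It has no atoms, because $U^{l-1}$ is bounded. Hence $U^{l-1}$ is harmonic on this disc, and the mean value property gives $U^{l-1}(0)=U^l(0)$.

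We repeat the argument down to $U^0$. Since $U^0(0)=0$, all the functions $U^k$ with $k<l$ are harmonic on $|t|<1/100$. For $k=l-1$, this gives (ii). By (\ref{eq-nearest}), the harmonic function $U^0+\log|t-b|$ is nonnegative. It vanishes at $0$, so it vanishes identically. This gives (i).
\end{proof}

\begin{Proposition}\label{prop-turn}
Let $L\ge300A+1$, let $(p_i)$ be an $L$-flat sequence, and let $b_i$ be a nearest singularity of $p_i$. For $i$ large, every path $\gamma$ starting at $0$ such that $\int_\gamma|dt|/|t-b_i|\le A$ can be followed from $p_i$.
\end{Proposition}
\begin{proof}
It suffices to treat an arbitrary sequence $\gamma_i$ of such paths. Cut $\gamma_i$ at points $t_{i,0}=0,\ldots,t_{i,L-1}$ into pieces on which the integral is at most $1/300$. The piece which starts at $t_{i,k}$ lies in the disc
$$|t-t_{i,k}|\le|t_{i,k}-b_i|/250,$$
and $e^{-A}|b_i|\le|t_{i,k}-b_i|\le e^A|b_i|$. We prove the following by induction on $k$.

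{\em Claim:} For $i$ large, $\gamma_i$ can be followed up to $t_{i,k}$. The points $p_{i,k}$ so reached form an $(L-k)$-flat sequence, and they have nearest singularities $b_{i,k}-t_{i,k}$ with $b_{i,k}=b_i+o(|b_i|)$.

This is clear for $k=0$. If it holds for some $k<L-1$, then $R(p_{i,k})\sim|t_{i,k}-b_i|$. So the next piece lies within $R(p_{i,k})/240$ of $t_{i,k}$, and it can be followed. By Lemma~\ref{lem-step}(ii), $(p_{i,k+1})$ is $(L-k-1)$-flat.

Choose nearest singularities $b_{i,k+1}-t_{i,k+1}$ of these points. By Lemma~\ref{lem-step}(i), applied to both sequences, $|t-b_{i,k}|/|t-b_{i,k+1}|\to1$ uniformly on a disc centered at $t_{i,k+1}$, of radius comparable to $|b_i|$. This forces $b_{i,k+1}-b_{i,k}=o(|b_i|)$. The claim is proved.
\end{proof}

\subsection{Proof of the Main Theorem}
By Theorem~\ref{thm-flat} and Proposition~\ref{prop-turn}, there exist $w\in\pi^{-1}(D)$ and $b_0\in\C$, with $|b_0|=R(w)$ as small as we wish, such that every path $\gamma$ starting at $0$ with $\int_\gamma|dt|/|t-b_0|\le A$ can be followed from $w$. We take $|b_0|$ so small that the translates by points of $D$ of these paths, and of the disc $|t|<2|b_0|$, lie in $\Delta$.

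In case (a), the solution at $a=\pi(w)$ with $z(a)=w$ has radius of convergence $|b_0|$. So it has an $A$-isolated singularity at $b=a+b_0$.

In case (b), we parametrize the paths proportionally to $\int|dt|/|t-b_0|$. They then lie in a compact family of paths, all of which satisfy the same bound. The possibility of lifting a path to the Riemann domain $M$ is an open condition. So all of them can be followed from each point $w'$ of a coordinate polydisc $U\subset\pi^{-1}(D)$ around $w$. The germ $F(w',\cdot)$ continues meromorphically along them, since the orbit of $w'$ is not contained in the polar set of $F$.

We now use Rothstein's theorem \cite{Ro}: if a function is holomorphic on $U\times\{|t|<r_1\}$ and each of its vertical slices extends meromorphically to $\{|t|<r_2\}$, then it extends meromorphically to $U\times\{|t|<r_2\}$. If all the germs $F(w',\cdot)$ extended meromorphically to $|t|<2|b_0|$, we would get $R(w)\ge2|b_0|$, which is false. So, for some $w'\in U$, the solution at $a=\pi(w')$ with $z(a)=w'$ has an $A$-isolated nonpolar singularity at $a+b_0$. \qed

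\subsection{Proof of the Corollaries}
We take $A=9$. Given $a$ and $b$, let $\Gamma$ be the path which goes radially from $a$ to the circle $|t-b|=3|b-a|$, and then turns once around it. This path satisfies condition (i) of Definition~\ref{def-isolated}, and the interior of the circle contains the disc of condition (ii).

\begin{proof}[Proof of Corollary~\ref{cor-painleve}]
The condition is clearly necessary. If the Painlev\'e property fails, the solution given by part (b) of the Main Theorem continues along $\Gamma$, and it does not extend to the interior of the circle.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-closed}]
Clearly, (i) implies (ii) and (iii). Suppose that $X$ is not complete. We can assume that $W$ is connected, and apply part (a) of the Main Theorem to $X+\partial/\partial t$ on $W\times\C$, with $\Delta$ large. We get a solution $z$ which continues along $\Gamma$ and does not extend to the interior of the circle. This contradicts (iii).

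Suppose that complete vector fields $X_j$ converge to $X$. Their entire solutions $z_j$ with $z_j(a)=z(a)$ converge to $z$ near $a$ and along $\Gamma$. So they are uniformly bounded on the circle and, by the maximum principle, in its interior. By Vitali's theorem, they converge there to an extension of $z$. Hence (ii) fails as well.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-growth}]
Let $\mathcal C_k$ be the set of complete polynomial vector fields whose dimension and degree are at most $k$, and whose coefficients have modulus at most one. It is compact, by Corollary~\ref{cor-closed}. The flow is continuous in the field, the initial point $z$ and the time $t$. So its norm has a finite maximum $\mathcal G_k(x)$ over $\mathcal C_k$ and $\|z\|,|t|\le x$.

We put $\mathcal G(x)=\mathcal G_{\lceil x\rceil}(x^2)$. For a system as in the statement, a nonzero constant multiple of $P\,\partial/\partial z+\partial/\partial t$ belongs to some $\mathcal C_k$. The estimate follows.
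\end{proof}

\section{Appendix A: Comparison of Masses}
We use the following theorem of Bedford and Taylor (\cite{BT}; see also \cite{De}, chapter III, \S3). If $u^0_j,\ldots,u^k_j$ are decreasing sequences of locally bounded psh functions with locally bounded limits $u^0,\ldots,u^k$, then
$$u^0_j\,\ddc u^1_j\wedge\cdots\wedge\ddc u^k_j\longrightarrow u^0\,\ddc u^1\wedge\cdots\wedge\ddc u^k$$
weakly. The next lemma is standard.

\begin{Lemma}\label{lem-comparison}
Let $\mathcal S$ be a closed positive current of bidimension $(k,k)$ on $V$, with $\int\omega^k\wedge\mathcal S<\infty$. If $u,v\in\vL$ and $u\le Bv+C$ with $B>0$, then
$$\int_V(\ddc u)^k\wedge\mathcal S\le B^k\int_V(\ddc v)^k\wedge\mathcal S<\infty.$$
\end{Lemma}
\begin{proof}
Let $k=1$. Fix $\eps>0$ and a compact set $Z\subset V$. For $C'$ large, the function $\max(u+C',Bv+\eps\ell)$ equals $u+C'$ near $Z$, and it equals $Bv+\eps\ell$ outside a compact set. By Stokes' formula,
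$$\int_Z\ddc u\wedge\mathcal S\le\int_V(B\,\ddc v+\eps\omega)\wedge\mathcal S.$$
We let $\eps\to0$ and let $Z$ exhaust $V$. Comparison with $\ell$ gives the finiteness. For general $k$, we replace the factors one at a time.
\end{proof}

\section{Appendix B: Bounded Forms}
We keep the notations $\beta$, $\vartheta'$ and $\widetilde\omega$ from the proof of Theorem~\ref{thm-flat}. The inequalities below are between densities on $\vN$.

\begin{Lemma}\label{lem-linear}
If $\eta$ is a $(G_1,G_2)$-bounded $(\nu,\nu)$-form, then
$$|\eta\wedge\beta|\le C\,(G_1^\nu\wedge\beta)^{1/2}\,(G_2^\nu\wedge\beta)^{1/2}.$$
If $\eta$ is a $(G,G)$-bounded $(\nu+1,\nu)$-form, then
\begin{equation}\label{eq-contract}
|\iota_Y\eta\wedge\beta|\le C\,(G^\nu\wedge\beta)^{1/2}\Big(G^{\nu+1}\wedge\omega^{n-\nu}\wedge\vartheta'+C'\vartheta_1\,G^{\nu+1}\wedge\widetilde\omega^{\,n-\nu}\wedge\vartheta\Big)^{1/2},
\end{equation}
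where $C'$ is a locally bounded function on $V$ which depends only on $X$.
\end{Lemma}
\begin{proof}
Write $\|v_1\wedge\cdots\wedge v_k\|^2_G=\det G(v_a,v_b)$. By orthogonalization, the two products in the definition of a bounded form can be replaced by these seminorms.

Let $e_1,\ldots,e_n$ be an $\omega$-orthonormal basis of $\ker d\pi\cap\ker ds$, and let $e_I$ run over the wedge products of $\nu$ of its elements. Put $dv=\omega^n\wedge\vartheta\wedge\vartheta'$. Up to constant factors,
$$\eta\wedge\beta=\sum_I\eta(e_I,\overline{e_I})\,dv,\qquad G^\nu\wedge\beta=\sum_I\|e_I\|_G^2\,dv.$$
The Cauchy--Schwarz inequality gives the first estimate. It also reduces the second one to a bound for $\sum_I\|Y\wedge e_I\|_G^2\,dv$.

Write $Y=Z+Y'$, where $Z$ is tangent to $V$, is $\omega$-orthogonal to $\ker d\pi$ and satisfies $d\pi(Z)=1$. On $V$, the form $\omega^n\wedge i\,d\pi\wedge d\bar\pi$ is a constant multiple of $|Z|_\omega^{-2}\omega^{n+1}$. Since $\vartheta_0\le1$, we get
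$$\sum_I\|Z\wedge e_I\|^2_G\,dv\le C\,G^{\nu+1}\wedge\omega^{n-\nu}\wedge\vartheta'.$$
The vector $Y'$ lies in $\ker d\pi$. Expanding it in an $\widetilde\omega$-orthonormal basis of this space, we get
$$\sum_I\|Y'\wedge e_I\|_G^2\,dv\le C\,|Y'|^2_{\widetilde\omega}\;\vartheta_1\,G^{\nu+1}\wedge\widetilde\omega^{\,n-\nu}\wedge\vartheta.$$
This proves (\ref{eq-contract}).
\end{proof}

\section{Appendix C: Comments on Effectivity}
The criterion of Corollary~\ref{cor-painleve} is analytic, and we do not obtain an algorithm which decides the Painlev\'e property. Likewise, the function $\mathcal G$ of Corollary~\ref{cor-growth} comes from a compactness argument. We do not prove that it can be taken to be of the type conjectured in \cite{Hay}, and the corollary says nothing about the entire solutions of a system which also has singular ones.

Finally, Corollary~\ref{cor-closed} refers to the usual topology. We expect the following stronger statement.

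\begin{Conjecture}
For all $n$ and $d$, the complete polynomial vector fields of degree at most $d$ on $\C^n$ form a Zariski closed set.
\end{Conjecture}

\end{document}
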